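\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{intromono}{Theorem \ref{Tmono}}
\newtheorem*{introirred}{Theorem \ref{Tirred}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\OO}{\mathcal O}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\mono}{\mathsf M}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title[Monodromy of the $p$-rank strata via stars]
{Monodromy of the $p$-rank strata via stars of supersingular elliptic curves}
\author{Claude}
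\date{Autonomous unpublished manuscript}

\begin{abstract}
Achter and Pries showed that each component of the stratum $\M_g^f$ of curves
of genus $g\ge 3$ and $p$-rank $f$ has $\ell$-adic monodromy group
$\Sp_{2g}(\ZZ_\ell)$ for all $\ell\neq p$. We give a short proof which uses
neither Hecke correspondences nor results on the subgroups of symplectic groups.
It rests on a first-order calculation of the Hasse--Witt matrix at a star of
supersingular elliptic curves. The same argument shows that $\M_g^f$ is
irreducible.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $C/k$
be a smooth projective curve of genus $g\ge 1$. The group $\Pic^0(C)[p](k)$ is an
$\FF_p$-vector space, whose dimension $f\le g$ is the $p$-rank of $C$. The curves
of $p$-rank $f$ form a reduced, locally closed substack $\M_g^f$ of the moduli
stack $\M_g$.

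Let $\ell\ne p$ be a prime and let $S\subset\M_g$ be a connected substack. The
fundamental group of $S$ acts on the $\ell$-torsion and on the $\ell$-adic Tate
module of the Jacobian of a fiber, preserving the Weil pairing. Write
$\mono_\ell(S)$ and $\mono_{\ZZ_\ell}(S)$ for the images of these actions. The
purpose of this paper is to give a simpler proof of the following theorem of
Achter and Pries \cite[Thm.~4.5]{AP}.

\begin{intromono}
Let $g\ge1$ and $0\le f\le g$, with $f\neq0$ if $g\le2$. For every prime
$\ell\ne p$ and every irreducible component $S$ of $\M_g^f$, one has
$\mono_\ell(S)\cong\Sp_{2g}(\ZZ/\ell)$ and
$\mono_{\ZZ_\ell}(S)\cong\Sp_{2g}(\ZZ_\ell)$.
\end{intromono}

The only earlier proof we know is that of \cite{AP}. It is the one outlined in
the survey \cite{Pries}, and recent work on the monodromy of divisors \cite{LW}
appeals to \cite{AP} for the nonordinary locus. That proof obtains the cases
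$g\le3$ from Chai's theorem on Hecke-invariant subvarieties \cite{Chai}, which
depends on the semisimplicity of pure sheaves, and from the theory of Newton
polygon strata. A nested induction then shows that each component degenerates to
chains of curves with any prescribed genera and $p$-ranks. The last step uses
homotopy sequences for stacks, a theorem on maximal subgroups of
$\Sp_{2g}(\ZZ/\ell)$, and a theorem on lifting surjectivity from $\ZZ/\ell$ to
$\ZZ_\ell$.

We replace these ingredients with two facts about a single kind of curve. A
\emph{star} of genus $g$ consists of a supersingular elliptic curve, its
\emph{center}, with $g-1$ supersingular elliptic \emph{tails} attached at
distinct points. For $g\ge3$, consider the locus of stable curves of $p$-rank at
most $f$.
\begin{enumerate}
\item[(i)] Every component contains a star (Proposition \ref{Pstar}).
\item[(ii)] A star lies on only one component, even after a level structure is
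added (Proposition \ref{Punique}).
\end{enumerate}
Fact (i) is a dimension count. Fact (ii) is the new point. To first order, the
Hasse--Witt matrix near a star is a generic symmetric arrowhead matrix, and the
$p$-rank equations for such a matrix can be solved by Cramer's rule. Given (i)
and (ii), one moves from star to star by fixing a tail and varying the rest of
the curve. This induction starts in genus two, involves only $p$-rank zero, and
treats all levels alike. It proves a stronger statement.

\begin{introirred}
Let $g\ge1$ and $0\le f\le g$, with $f\neq0$ if $g\le2$, and let $N\ge3$ be prime
to $p$. The moduli space of curves of compact type of genus $g$ and $p$-rank at
most $f$, with symplectic level-$N$ structure, is irreducible.
\end{introirred}

In particular $\M_g^f$ is irreducible in these cases. This answers
\cite[Question 3.8]{AP} and a question in \cite[\S2]{FvdG}; we have not found it
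in the literature for $g\ge4$ and $f<g$. Fact (ii) also justifies the passage
from the closure of a stratum to the stratum itself, which is treated only
briefly in \cite{AP}; see Remark \ref{Rbranches}.

Several of the ideas are borrowed. The dimension count behind (i) is that of
\cite[Lemma 2.5]{FvdG} and \cite[\S3]{AP}. Computing monodromy by degeneration
follows Ekedahl \cite{Ek}, and the use of two copies of $\Sp_{2g-2}$ comes from
\cite{AP07,AP}. Koblitz \cite{Ko} studied $p$-rank loci by deforming the
Hasse--Witt matrix. For strata of abelian varieties, irreducibility is deduced
from connectedness and local structure in \cite{vdG,EvdG}. The genus two facts in
Lemma \ref{Lbase} are known from the work of Koblitz and of Ekedahl and Oort
\cite[\S7]{Oort}; we include their proofs. Apart from standard facts about moduli
spaces and de Rham cohomology, the only geometric results we quote are the two
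dimension statements in Theorem \ref{Tdim}.

\section{Background}

All schemes and stacks are defined over $k$. Loci carry their reduced structure,
and ``component'' means irreducible component. Fix an integer $N\ge3$ prime to $p$
and an isomorphism $\mu_N\cong\ZZ/N$.

\subsection{Moduli spaces}\label{Smoduli}

Let $\Mb_{g;r}$ be the smooth proper stack of stable curves of genus $g$ with $r$
marked points. We interpret $\M_1$ and $\Mb_1$ as $\M_{1;1}$ and $\Mb_{1;1}$. The
forgetful map $\phi\colon\Mb_{g;r+1}\to\Mb_{g;r}$ is the universal curve
\cite{Kn}.

Let $X_g$ be the moduli space of stable curves $C$ of genus $g$ and compact type,
equipped with a symplectic isomorphism $\Pic^0(C)[N]\cong(\ZZ/N)^{2g}$. It is an
$\Sp_{2g}(\ZZ/N)$-torsor over an open substack of $\Mb_g$. Its objects have no
nontrivial automorphisms, by \cite[Thm.~1.13]{DM} and Serre's lemma, and it is a
smooth scheme. For $g\le2$, the Torelli map identifies $X_g$ with the moduli space
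of principally polarized abelian varieties with symplectic level-$N$ structure,
which is irreducible \cite[IV.5.10]{FC}.

\subsection{The $p$-rank}

For a matrix $T$, let $T^{(p^j)}$ be the result of raising each entry to the power
$p^j$. If $T$ is square of size $g$, put
\[
f(T)=\operatorname{rank}\bigl(T\,T^{(p)}\cdots T^{(p^{g-1})}\bigr).
\]
The condition $f(T)\le f$ is given by homogeneous equations in the entries of $T$.
The $p$-rank of a stable curve $C$ is $f(T)$, where $T$ is the Hasse--Witt matrix,
that is, the matrix of the Frobenius operator $F$ on $H^1(C,\OO_C)$. The curve is
\emph{superspecial} if $F=0$. If $Y$ is a space of curves or of matrices, then
$Y^{\le f}$ denotes the closed locus where $f(T)\le f$.

\begin{theorem}\label{Tdim}
Let $g\ge2$ and $0\le f\le g$.
\begin{enumerate}
\item[(a)] \textup{(Diaz, Looijenga \cite[p.~412]{Lo})} A complete subvariety of
$\M_g$ has dimension at most $g-2$.
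\item[(b)] \textup{(Faber, van der Geer \cite[Thm.~2.3]{FvdG})} The locus
$\Mb_g^{\le f}$ has pure codimension $g-f$ in $\Mb_g$.
\end{enumerate}
\end{theorem}

\subsection{Clutching maps}

The boundary of $\Mb_g$ is the union of the divisors $\Delta_0$ and $\Delta_i$,
$1\le i\le g-1$. These are the images of the finite clutching maps
\[
\kappa_0\colon\Mb_{g-1;2}\to\Mb_g,\qquad
\kappa_i\colon\Mb_{i;1}\times\Mb_{g-i;1}\to\Mb_g.
\]
The $p$-rank increases by one under $\kappa_0$ and is additive under $\kappa_i$.
Thus
\begin{equation}\label{Eclutch}
\kappa_0^{-1}(\Mb_g^{\le f})=\Mb_{g-1;2}^{\le f-1},\qquad
\kappa_i^{-1}(\Mb_g^{\le f})=\bigcup\,\Mb_{i;1}^{\le f_1}\times\Mb_{g-i;1}^{\le f_2},
\end{equation}
where the union is over $f_1+f_2=f$ with $0\le f_1\le i$ and $0\le f_2\le g-i$.

\subsection{The derivative of the Hasse--Witt matrix}\label{Sderiv}

Let $\pi$ be the universal curve over $X_g$, $g\ge2$. Let $\HH$ be the first de
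Rham cohomology of its Jacobian, with its symplectic pairing and Gauss--Manin
connection $\nabla$. The Hodge bundle $\EE=\pi_*\omega_\pi$ is a Lagrangian
subbundle, and $\HH/\EE=R^1\pi_*\OO=\EE^\vee$. Frobenius induces a $p$-linear map
$\Phi\colon\EE^\vee\to\HH$ which lifts $F$. It satisfies $\nabla\circ\Phi=0$ and
identifies $(\EE^\vee)^{(p)}$ with a Lagrangian subbundle of $\HH$. See
\cite[\S\S1--2]{Katz} for this formalism.

Deformation theory identifies $\Omega^1_{X_g}$ with
$\pi_*(\Omega_\pi\otimes\omega_\pi)$. Here $\Omega_\pi\subset\omega_\pi$ is the
subsheaf of sections which vanish along the nodes. All nodes are separating, so
sections of $\EE$ have no residues and lie in $\Omega_\pi$. Two sections
$\eta,\eta'$ of $\EE$ therefore have a product $\eta\eta'\in\Omega^1_{X_g}$. With
a suitable sign convention, the Kodaira--Spencer formula reads
$\langle\nabla\eta,\eta'\rangle=\eta\eta'$. It is classical for smooth curves, and
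it holds on all of $X_g$ by density.

On a fiber $C$ the product has the following description. Modulo torsion, it is
the usual quadratic differential on each component of $C$. If $\eta$ and $\eta'$
are supported on disjoint components, then $\eta\eta'=0$. Suppose they are
supported on two components meeting at a node $P$ with local equation $ss'=0$, and
write $\eta=a\,ds$ and $\eta'=a'\,ds'$. Then
\begin{equation}\label{Enode}
\eta\eta'=a(P)\,a'(P)\;ds\otimes ds',
\end{equation}
and $ds\otimes ds'$ spans the one-dimensional torsion of
$\Omega_C\otimes\omega_C$ at $P$.

Now let $(e_j)$ be a basis of $\EE^\vee$ near a point $x$, with dual basis
$(\eta_i)$. The Hasse--Witt matrix is $T_{ij}=\langle\eta_i,\Phi e_j\rangle$, so
$dT_{ij}=\langle\nabla\eta_i,\Phi e_j\rangle$. If $Fe_j$ vanishes at $x$, then
$\xi_j=(\Phi e_j)(x)$ is a nonzero element of $\EE_x$, and
\begin{equation}\label{Ederiv}
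dT_{ij}(x)=\eta_i\,\xi_j.
\end{equation}

\section{The $p$-rank strata near a star}

\subsection{Stars in the boundary}

\begin{lemma}\label{Lfull}
Let $0\le f\le g$.
\begin{enumerate}
\item[(a)] If $g\ge2$ and $Z$ is a component of $\Mb_g^{\le f}$, then for each
$i\ge0$ the locus $\kappa_i^{-1}(Z)$ is a union, possibly empty, of components of
$\kappa_i^{-1}(\Mb_g^{\le f})$.
\item[(b)] The generic curve in a component $Z$ of $\Mb_{g;r}^{\le f}$ is smooth,
and the components of $\Mb_{g;r+1}^{\le f}$ are the loci $\phi^{-1}(Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\phi$ is flat, Theorem \ref{Tdim}(b) and its evident analogue for
$\Mb_{1;1}$ show that $\Mb_{g;r}^{\le f}$ has pure codimension $g-f$. Hence so do
the loci \eqref{Eclutch}. As $\Mb_g$ is smooth, each component of
$\kappa_i^{-1}(Z)$ has codimension at most $g-f$. This proves (a). The loci
\eqref{Eclutch} have smaller dimension than $\Mb_g^{\le f}$, so no component of
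the latter lies in the boundary. Part (b) follows by induction on $r$, because a
flat family over an irreducible base with irreducible generic fiber is
irreducible.
\end{proof}

\begin{proposition}\label{Pstar}
Let $g\ge1$ and $0\le f\le g$. Every component $Z$ of $\Mb_g^{\le f}$ contains a
star.
\end{proposition}

\begin{proof}
This is clear for $g=1$, so let $g\ge2$. By induction and Lemma \ref{Lfull}(b),
every component of $\Mb_{h;1}^{\le f'}$ with $1\le h<g$ contains a star marked at
a point of its center. By Lemma \ref{Lfull}(a), if $Z$ meets $\Delta_i$ with
$i\ge1$, then $Z$ contains a curve made of two stars, of genera $i$ and $g-i$,
joined at their centers. For $i=1$ this curve is a star, and for every $i\ge1$ it
lies in $\Delta_1$. It therefore suffices to show that $Z$ meets some $\Delta_i$
with $i\ge1$.

By Theorem \ref{Tdim}, $\dim Z\ge2g-3>g-2$ and $Z$ meets the boundary. Suppose it
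meets $\Delta_0$. By Lemma \ref{Lfull}, $Z$ contains $\kappa_0(\phi^{-1}(y))$ for
some $y\in\Mb_{g-1;1}$. Letting the two marked points collide gives a curve in $Z$
with a nodal tail of genus one, which lies in $\Delta_1$.
\end{proof}

\subsection{Arrowhead matrices}

Put $n=g-1$. Write a $g\times g$ matrix in block form
$T=\left(\begin{smallmatrix}t_0&b\\ a&B\end{smallmatrix}\right)$, with $B$ of size
$n\times n$. When $B$ is invertible, define row vectors $y_0=bB^{-1}$ and
$y_j=y_{j-1}^{(p)}B^{-1}$, and set
\[
\sigma_0=y_0a-t_0,\qquad\sigma_1=y_1a+1,\qquad\sigma_j=y_ja\quad(j\ge2).
\]

\begin{lemma}\label{Lequations}
If $B$ is invertible, then $f(T)\le f$ if and only if $\sigma_j=0$ for
$0\le j<g-f$.
\end{lemma}

\begin{proof}
The nilpotent part of the semilinear operator $\Psi(v)=(vT)^{(1/p)}$ on row
vectors has dimension $d=g-f(T)$. We show that $d$ is the least $j$ with
$\sigma_j\ne0$. Put $v_{-1}=0$, $v_0=(-1,y_0)$, and $v_j=(0,y_j)$ for $j\ge1$.
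Then
\[
v_jT=v_{j-1}^{(p)}+\sigma_j\cdot(1,0)\qquad(j\ge0).
\]
Any $v$ with $vT\in k\cdot(1,0)$ is a multiple of $v_0$. So if $\sigma_0\ne0$,
then $T$ is invertible and $d=0$. If $\sigma_0=0$, then $(1,0)$ is not in the row
space of $T$, and $\ker\Psi=kv_0$, so the nilpotent part is a single Jordan block.
Suppose that $\sigma_0=\dots=\sigma_{j-1}=0$. Then $\Psi^{j-1}v_{j-1}=v_0$. Hence
$j\le d$, with strict inequality exactly when $v_{j-1}$ is in the image of $\Psi$.
By the displayed formula, this happens exactly when $\sigma_j=0$.
\end{proof}

Let $A\cong\mathbb A^{2n+1}$ be the space of symmetric \emph{arrowhead matrices}
\[
\begin{pmatrix}
t_0&q_1&\cdots&q_n\\
q_1&t_1&&\\
\vdots&&\ddots&\\
q_n&&&t_n
\end{pmatrix}.
\]
Let $U^f\subset A^{\le f}$ be the open subset where $q_it_i\ne0$ for all
$1\le i\le n$.

\begin{lemma}\label{Larrow}
Let $n\ge2$ and $0\le f\le n$, and put $m=n-f$.
\begin{enumerate}
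\item[(a)] The locus $U^f$ is irreducible of dimension $n+f$. At each of its
points, the functions $\sigma_0,\dots,\sigma_m$ on $A$ have independent
differentials.
\item[(b)] The closure of $U^f$ is the only component of $A^{\le f}$ of dimension
at least $n+f$.
\end{enumerate}
\end{lemma}

We use Moore's identity \cite[\S1.3]{Goss}: the determinant
$R=\det(\beta_i^{p^{j-1}})_{1\le i,j\le n}$ is the product of the nonzero
$\FF_p$-linear forms in $\beta_1,\dots,\beta_n$, one from each proportionality
class. Consequently, if $\beta_1,\dots,\beta_n\in k$ span an $\FF_p$-space of
dimension $\rho$, then any $\rho$ consecutive terms of the sequence of vectors
$\beta^{(p)},\beta^{(p^2)},\dots$ form a basis of the span of the whole sequence.

\begin{proof}
(a) Change coordinates on the torus $\prod q_it_i\neq0$ by setting $z_i=q_i/t_i$
and $w_i=q_i^{p-1}/t_i^p$; the inverse is $q_i=z_i^p/w_i$, $t_i=z_i^{p-1}/w_i$.
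The equation $\sigma_0=0$ determines $t_0$, which occurs in no other $\sigma_j$.
The $i$th entry of $y_j$ is $q_i^{p^j}/t_i^{1+p+\dots+p^j}$. Writing
$u_i=z_i^{p+1}$ and $w_i=\beta_i^{p-1}$, the remaining equations of $U^f$ become
\begin{equation}\label{Elinear}
\sigma_1=1+\sum_iu_i=0,\qquad
\sigma_j=\sum_i\beta_i^{p^j-p}\,u_i=0\quad(2\le j\le m),
\end{equation}
with no equations if $m=0$. These are linear in $u$, and each coefficient is a
power of some $w_i^p$.

If $\rho<m$, then $\sigma_2=\dots=\sigma_m=0$ forces $\sum u_i=0$, so there is no
solution. If $\rho\ge m$, then the system has rank $m$. Since
$d\sigma_j=\sum_i\beta_i^{p^j-p}z_i^p\,dz_i$ for $j\ge1$, the differentials are
independent, and $U^f$ is smooth of dimension $n+f$. Moreover, the solutions
$(u,w)\in\mathbb G_m^{2n}$ of \eqref{Elinear} form an open subset $V^f$ of an
affine space bundle over an open subset of the $w$-torus. The map $U^f\to V^f$ is
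a $\mu_{p+1}^n$-torsor, so each connected component of $U^f$ maps onto $V^f$,
which contains $V^0$. It therefore suffices to show that $U^0$ is nonempty and
connected.

For $f=0$, Cramer's rule identifies $V^0$ with the open set $R\neq0$ of the
$w$-torus, with
\[
u_i=\pm\bigl(\beta_iR_i^p/R\bigr)^p,
\]
where $R_i$ is the Moore determinant of the variables other than $\beta_i$.
Suppose that $\prod u_i^{c_i}=h^{p+1}$ with $h\in k(w_1,\dots,w_n)$. By Kummer
theory, we must show that $p+1$ divides every $c_j$. We compare orders of
vanishing in $\beta$-space.
\begin{itemize}
\item Along $\beta_1+\dots+\beta_n=0$, each $u_i$ has order $-p$, because $n\ge2$.
Thus $p+1$ divides $\sum_ic_i$.
\item Along $\beta_j=0$, the order of $u_i$ is $p(p-1)$ for $i\ne j$ and $0$ for
$i=j$, while the order of $h$ is a multiple of $p-1$. Thus $p+1$ divides
$\sum_{i\ne j}c_i$.
\end{itemize}
Subtracting, $p+1$ divides $c_j$.

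(b) Let $K$ be a component of dimension at least $n+f$. It is a cone, so it
contains $0$. The fiber over $0$ of the map $(q_1,\dots,q_n)\colon K\to\mathbb A^n$
consists of diagonal matrices of rank at most $f$, and so has dimension at most
$f$. Hence this map is dominant.

Let $I$ be the set of $i\ge1$ such that $t_i$ vanishes on $K$, and suppose
$I\neq\emptyset$. From $n+f\le\dim K\le2n+1-|I|$ we get $f\le n+1-|I|$. Take a
general $T\in K$, put $F(v)=Tv^{(p)}$, and let $e=\sum_{i\in I}q_ie_i$, where
$e_0,\dots,e_n$ is the standard basis. Let $J=\{1,\dots,n\}\setminus I$. Then
\[
Fe=\Bigl(\sum_{i\in I}q_i^{p+1}\Bigr)e_0,\qquad
Fe_j=q_je_0+t_je_j\quad(j\in J),\qquad
Fe_0=t_0e_0+e+\sum_{j\in J}q_je_j.
\]
Here $\sum_{i\in I}q_i^{p+1}\ne0$ by dominance, and $t_j\ne0$ for $j\in J$. So $F$
maps the span of $e_0$, $e$ and the $e_j$ $(j\in J)$ onto itself. This gives
$f\ge n+2-|I|$, a contradiction. Hence $I=\emptyset$ and $K$ meets $U^f$. Now
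apply (a).
\end{proof}

\subsection{Components through a star}

Call $x\in X_g(k)$ an \emph{arrowhead point} if, in some local basis, $T(x)=0$ and
the derivative $dT$ maps the tangent space $\Theta_x$ of $X_g$ onto $A$.

\begin{lemma}\label{Lpoints}
With any level structure, the following curves are arrowhead points:
\begin{enumerate}
\item[(a)] a star of genus $g\ge3$;
\item[(b)] the curve obtained from any superspecial stable curve $D$ of genus two
by attaching a supersingular elliptic tail at a suitable point $P\in D$.
\end{enumerate}
\end{lemma}

\begin{proof}
On a smooth superspecial curve, $\Phi$ is a $p$-linear bijection
$H^1(\OO)\to H^0(\omega)$. Its matrix $G$ in dual bases becomes $Q^tGQ^{(p)}$
under a change of basis $Q$. By Lang's argument there is only one orbit of
invertible matrices: the orbit maps are \'etale, so every orbit is open. We may
thus choose bases on each component of our curve so that $\Phi e_j=\eta_j$. Then
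$dT_{ij}=\eta_i\eta_j$ by \eqref{Ederiv}. We must check that $\eta_i\eta_j=0$ for
$1\le i<j\le n$ and that the other $2n+1$ products are independent.

In case (a), let $\eta_0$ be the form on the center. The tails are disjoint, which
gives the vanishing. The squares $\eta_i^2$ are independent modulo torsion. By
\eqref{Enode}, the products $\eta_0\eta_i$ with $i\ge1$ are nonzero torsion
sections supported at distinct nodes.

In case (b), if $D$ is singular then any smooth point $P$ gives a star. Otherwise,
let $\eta_0,\eta_1$ be the forms on $D$, and let $P$ be a zero of $\eta_1$. Then
$\eta_0(P)\ne0$. By \eqref{Enode}, $\eta_1\eta_2=0$ and $\eta_0\eta_2$ is a
nonzero torsion section. The products
$\eta_0^2,\eta_0\eta_1,\eta_1^2,\eta_2^2$ are independent modulo torsion.
\end{proof}

\begin{proposition}\label{Punique}
Let $g\ge3$ and $0\le f\le g$. An arrowhead point $x$ lies on exactly one
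component of $X_g^{\le f}$.
\end{proposition}

\begin{proof}
Since $X_g$ is smooth, we may assume $f<g$. Fix $\tau\in\Theta_x$ with
$dT(\tau)\in U^f$. Let $Z$ be any component through $x$. Its tangent cone has
codimension $g-f$ in $\Theta_x$. This cone lies in $dT^{-1}(A^{\le f})$, because
the equations for $f(T)\le f$ are homogeneous. As $dT$ is a linear surjection onto
$A$, Lemma \ref{Larrow} shows that the cone is the closure of $dT^{-1}(U^f)$. So
the strict transform $\widetilde Z$ of $Z$ in the blow-up of $X_g$ at $x$ passes
through $[\tau]$.

Choose a local function $\epsilon$ with $\epsilon(x)=0$ and $d\epsilon(\tau)=1$.
Near $[\tau]$, the matrix $T'=T/\epsilon$ is regular, the exceptional divisor is
the affine hyperplane $d\epsilon=1$ in $\Theta_x$, and $T'$ restricts there to
$dT$. Scaling does not change $f(T)$. By Lemma \ref{Lequations}, the $g-f$
functions $\sigma_j(T')$, $0\le j<g-f$, therefore vanish on $\widetilde Z$ near
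$[\tau]$.

The functions $\sigma_j\circ dT$ have independent differentials at $\tau$ by Lemma
\ref{Larrow}(a). They vanish along $k^\times\tau$, so their differentials remain
independent on the hyperplane $d\epsilon=1$. Thus the $\sigma_j(T')$ cut out a
smooth subvariety of codimension $g-f$ near $[\tau]$. For dimension reasons it
coincides there with $\widetilde Z$, and this determines $Z$.
\end{proof}

\section{Monodromy}

\subsection{The base case}

We use the fact that the zero locus of a section of an ample line bundle on an
irreducible projective surface is connected (apply \cite[III.7.9]{Ha} to the
normalization).

\begin{lemma}\label{Lbase}
The surface $X_2^{\le1}$ is irreducible. The curve $X_2^{\le0}$ is connected, and
it is smooth away from the superspecial points.
\end{lemma}

\begin{proof}
In genus two, the product $\operatorname{Sym}^2\EE\to\Omega^1_{X_2}$ is an
isomorphism. By \eqref{Ederiv}, the superspecial points are therefore isolated. At
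a point where $F$ has rank one, choose a local basis $e_1,e_2$ such that $Fe_2$
vanishes at the point. Then $dT_{12}$ and $dT_{22}$ are independent by
\eqref{Ederiv}. Hence $d(\det T)=T_{11}\,dT_{22}-T_{21}\,dT_{12}\ne0$, and
$X_2^{\le1}$ is smooth there. If the point has $p$-rank zero, we may take
$e_2=Fe_1$. Then $X_2^{\le0}$ is given locally by $T_{12}=T_{22}=0$, and it too is
smooth there.

Let $X^*$ be the minimal compactification of $X_2$ \cite[V.2.3, V.2.5]{FC}. It is
a normal projective threefold with one-dimensional boundary, and a power of
$\lambda=\det\EE$ extends to an ample line bundle on it. The limit in $X^*$ of a
semiabelian degeneration is determined, up to finitely many choices, by the
abelian part of the special fiber. The $p$-rank cannot rise under specialization,
and a torus contributes its dimension to the $p$-rank. So $X_2^{\le0}$ is closed
in $X^*$, and the closure $W$ of $X_2^{\le1}$ has finitely many boundary points,
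all with supersingular elliptic abelian part. Thus the smooth open set
$W^\circ\subset X_2^{\le1}$ where $F$ has rank one has finite complement in $W$.

A power of the section $\det T$ of $\lambda^{p-1}$ extends to $X^*$, with zero
locus $W$. A general hyperplane section $H$ of $X^*$ is irreducible and misses
$W-W^\circ$. Then $H\cap W$ is a connected subset of $W^\circ$ which meets every
component of $W$. Distinct components cannot meet in $W^\circ$, so $W$ is
irreducible.

On $W^\circ$, let $K$ and $L$ be the kernel and image of
$F\colon(\EE^\vee)^{(p)}\to\EE^\vee$. Then $K$ is the intersection of the two
Lagrangian subbundles of $\HH$, and $\EE^\vee/L$ is the quotient of $\HH$ by their
sum. Hence $\EE^\vee/L\cong K^{-1}$. Taking determinants gives
$K\otimes L\cong\lambda^{-p}$ and $K^{-1}\otimes L\cong\lambda^{-1}$, so
$L^2\cong\lambda^{-p-1}$. The restriction $F\colon L^p\to L$ vanishes exactly where
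the $p$-rank is zero, and its square is a section of $\lambda^{p^2-1}$. A power of
this section extends to the normalization of $W$. The image in $W$ of its zero
locus is a connected closed curve, which agrees with $X_2^{\le0}$ outside a finite
set. Since $X_2^{\le0}$ is also closed and of pure dimension one, the two are
equal.
\end{proof}

\subsection{Monodromy of the $p$-rank strata}

\begin{theorem}\label{Tirred}
Let $g\ge1$ and $0\le f\le g$, with $f\neq0$ if $g\le2$. Then $X_g^{\le f}$ is
irreducible.
\end{theorem}

\begin{proof}
For $g\le2$, see Section \ref{Smoduli} and Lemma \ref{Lbase}. Let $g\ge3$. We now
use the word star for a point of $X_g$ whose underlying curve is a star. Every
component of $X_g^{\le f}$ contains a star by Proposition \ref{Pstar}, and every
star lies on only one component by Lemma \ref{Lpoints} and Proposition
\ref{Punique}. All stars have $p$-rank zero. It therefore suffices, for every $f$,
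to show that all stars lie on one component of $X_g^{\le0}$. We do this by
induction on $g$.

A \emph{framed tail} of a star is a tail $E$ together with the embedding
$\iota\colon E[N]\to(\ZZ/N)^{2g}$ given by the level structure.

\medskip\noindent
\textbf{Claim:} The stars with a given framed tail $(E,\iota)$ lie on one
component of $X_g^{\le0}$.

Fix a symplectic basis of $\iota(E[N])^\perp$. Attaching $(E,\iota)$ then defines
a morphism $\kappa$ from the universal curve over $X_{g-1}^{\le0}$ to
$X_g^{\le0}$, whose image contains all these stars. Let $Y$ be a component of
$X_{g-1}^{\le0}$. The universal curve over $Y$ is irreducible, since its generic
fiber is smooth by Lemma \ref{Lfull}(b). So $\kappa$ maps it into some component
$Z_Y$ of $X_g^{\le0}$. If $g\ge4$, there is only one $Y$, by induction. Let $g=3$.
If distinct components $Y$ and $Y'$ meet, they do so at a superspecial curve $D$,
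by Lemma \ref{Lbase}. By Lemma \ref{Lpoints}(b), $Z_Y$ and $Z_{Y'}$ then share an
arrowhead point $\kappa(D,P)$, so they are equal. Since $X_2^{\le0}$ is connected,
all the $Z_Y$ coincide. This proves the claim.

\medskip\noindent
\textbf{Changing the level structure:}
Let $Z$ be a component of $X_g^{\le0}$ and let $x\in Z$ be a star. Number its
elliptic curves $E_1,\dots,E_g$ so that $E_1$ and $E_g$ are tails, and let
$a_i,b_i$ be a symplectic basis of $E_i[N]\subset(\ZZ/N)^{2g}$. If
$\gamma\in\Sp_{2g}(\ZZ/N)$ fixes $E_1[N]$ or $E_g[N]$ pointwise, then $x$ and
$\gamma x$ share a framed tail, so $\gamma Z=Z$.

The group $\Sp_{2g}(\ZZ)$, and hence its quotient $\Sp_{2g}(\ZZ/N)$, is generated
by the transvections along the vectors $a_i$, $b_i$ and $a_i-a_{i+1}$ (see, e.g.,
\cite[Thms.~4.13 and 6.4]{FM}). Since $g\ge3$, each of these fixes $E_1[N]$ or
$E_g[N]$ pointwise. So $Z$ is stable under $\Sp_{2g}(\ZZ/N)$, and the component
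through a star does not depend on its level structure.

\medskip\noindent
\textbf{Changing the curve:}
By the claim, two stars now lie on the same component whenever a tail of one is
isomorphic to a tail of the other. Given any two stars, there is a third which
shares a tail with each, because $g-1\ge2$. So all stars lie on one component.
\end{proof}

\begin{theorem}\label{Tmono}
Let $g\ge1$ and $0\le f\le g$, with $f\neq0$ if $g\le2$. For every prime
$\ell\ne p$ and every irreducible component $S$ of $\M_g^f$, one has
$\mono_\ell(S)\cong\Sp_{2g}(\ZZ/\ell)$ and
$\mono_{\ZZ_\ell}(S)\cong\Sp_{2g}(\ZZ_\ell)$.
\end{theorem}

\begin{proof}
Take $N=\ell^r$ with $r\ge2$. The preimage of $\M_g^f$ in $X_g$ is a nonempty open
subset of $X_g^{\le f}$, so it is irreducible by Theorem \ref{Tirred}. Thus
$S=\M_g^f$, and the $\Sp_{2g}(\ZZ/\ell^r)$-torsor of level structures over $S$ is
connected. This says that $\pi_1(S)\to\Sp_{2g}(\ZZ/\ell^r)$ is surjective. Reducing
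modulo $\ell$ gives the first assertion, and passing to the limit over $r$ gives
the second.
\end{proof}

\begin{remark}
The exception $(g,f)=(2,0)$ is visible in \eqref{Elinear}. For $n=1$ the system is
the single equation $z_1^{p+1}=-1$. Its solutions correspond to the $p+1$ branches
of the supersingular locus found by Koblitz \cite[p.~193]{Ko}.
\end{remark}

\begin{remark}\label{Rbranches}
The proof of \cite[Thm.~4.5]{AP} begins by replacing $S$ with its closure (in the
locus of compact type). This preserves the monodromy group if the closure is
geometrically unibranch, but it need not do so for an arbitrary variety. For
example, a nodal rational curve has connected \'etale covers which split over its
smooth locus. One has to exclude the possibility that different components of the
level cover of the closure meet only along the boundary. We do not see how to do
this without local information such as Proposition \ref{Punique}. The proof above
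applies unchanged to every dense open substack of $\M_g^f$, including the smooth
locus used for the applications in \cite[\S5]{AP}.
\end{remark}

\end{document}
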